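\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\dfn}[1]{\textit{\textbf{#1}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Sl}{\mathcal{S}}
\newcommand{\git}{/\!\!/}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}
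\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Lie}{Lie}

\title{The hyperk\"ahler Moore--Tachikawa TQFT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Moore--Tachikawa variety, hyperk\"ahler quotient, Nahm's equations, K-stability}

\begin{document}

\begin{abstract}
Moore and Tachikawa predicted that their holomorphic symplectic TQFT lifts to a hyperk\"ahler-valued theory on surfaces with area. We construct this lift for every connected complex simple group and in every genus. Each surface with area is assigned an affine variety with a global K\"ahler potential. The potential is hyperk\"ahler on a dense Zariski-open subset, and on the whole smooth locus in genus zero. Gluing surfaces corresponds to hyperk\"ahler reduction. The cylinder and the disc receive the metrics of Kronheimer and Bielawski, while a sphere with at least three holes converges to a canonical hyperk\"ahler cone as its area tends to zero.
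\end{abstract}

\maketitle
\begin{scriptsize}
\tableofcontents
\end{scriptsize}

\section{Introduction}

\subsection{Informal context}
When a holomorphic symplectic variety is a Marsden--Weinstein--Meyer reduction, the hyperk\"ahler quotient \cite{HKLR} often supplies it with a metric. Crooks and Mayrand \cite{CM1} introduced a more general reduction, taken along a submanifold and by a groupoid. They point out that the usual arguments for descending a metric fail in this generality \cite[\S4.3]{CM1}.

The failure matters most for the example that motivated their work. Let $G$ be a connected complex simple group with maximal compact subgroup $K$. Reducing $T^*G^n$ along a diagonal Slodowy slice and affinizing, one obtains the Ginzburg--Kazhdan scheme $\Z_n$ \cite{GK}. This is the value of the Moore--Tachikawa TQFT \cite{MT} on the sphere $C_n$ with $n$ boundary circles. In physics $\Z_n$ is a Higgs branch, so it should be hyperk\"ahler and the gluing isomorphisms should be isometries.

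Moore and Tachikawa explain in \cite[\S5]{MT} why they left metrics out of their axioms. The cylinder is sent to $T^*G$. Kronheimer's metric on this space depends on a length, and lengths add under hyperk\"ahler reduction, so there is no identity morphism. They propose that a hyperk\"ahler theory does exist on \emph{surfaces with positive area}, where areas add under gluing. We prove this proposal.

\subsubsection*{Earlier work}
The holomorphic gluing laws are known for schemes \cite{GK,BFN2,Ara,CM2}. In type $A$ the $\Z_n$ are Coulomb branches \cite{BFN2}, and hence varieties with symplectic singularities \cite{Bel}. The metrics for $n=2$ and $n=1$ are due to Kronheimer \cite{Kro} and Bielawski \cite{Bi1}, and further constructions related to $\Z_n$ appear in \cite{Bi2}. Gaiotto--Moore--Tachikawa \cite{GMT} studied the dependence on area by physical methods. We take from them the idea that equality of the Casimirs on different legs lets one move area across a surface. Maiza \cite{Mai} recently built a different hyperk\"ahler field theory from Nahm's equations on graphs.

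\subsubsection*{Method}
We first treat area zero, where the metric should be a Ricci-flat cone. Namikawa--Odaka \cite{NO} used a two-step degeneration to find hyperk\"ahler cone metrics on singularities of smoothable projective symplectic varieties. We borrow this strategy, replacing the compactification by a Bochner inequality and the scarcity of $G^n$-invariants on $\Z_n$. Uniqueness of the cone metrics then forces the gluing law. Area is added by attaching Kronheimer's cylinder, and a Hamilton--Jacobi equation shows that the choice of leg is immaterial. A scaling argument identifies a capped pair of pants with the cylinder.

\subsection{Statement of main results}

\subsubsection{Hyperk\"ahler varieties}\label{defs}
Since our spaces are singular, we record metrics by global potentials. Let $H$ be a connected semisimple group with a chosen maximal compact subgroup $H_c$. Let $X$ be a Hamiltonian $H$-variety, meaning a reduced affine Poisson scheme of finite type with a Hamiltonian action. A \dfn{potential} on $X$ is a continuous, $H_c$-invariant, plurisubharmonic function $\rho:X\to\R$ such that
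\begin{itemize}
\item[(P1)] every set $\{\rho\le c\}$ is proper over $X\git H$, and
\item[(P2)] $\rho$ is strictly convex on every non-constant curve $s\mapsto e^{is\zeta}p$, where $\zeta\in\Lie(H_c)$.
\end{itemize}
We call $\rho$ \dfn{hyperk\"ahler} on a smooth symplectic open set $(U,\omega)$ if it is smooth there and $\ddb\rho$, $\operatorname{Re}\omega$, $\operatorname{Im}\omega$ are the K\"ahler forms of a hyperk\"ahler metric. The pair $(X,\rho)$ is a \dfn{hyperk\"ahler variety} if $X$ is irreducible and this holds on a dense Zariski-open set. Isomorphisms must preserve potentials, and potentials add under products.

Let $H'\subseteq H$ be the complexification of a connected semisimple subgroup of $H_c$, with moment map $\mu'$. The \dfn{reduction} of $(X,\rho)$ by $H'$ is
\begin{equation}\label{red}
\bar X\coloneqq(\mu'^{-1}(0)\git H')_{\mathrm{red}},\qquad
\bar\rho(z)\coloneqq\min\{\rho(p):p\in\mu'^{-1}(0)\text{ lies over }z\}.
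\end{equation}
This is the hyperk\"ahler quotient written in terms of potentials; see \S\ref{KN}. To \dfn{glue} two copies of $G$ acting on $X$ is to reduce by $\{(g,\vartheta(g)):g\in G\}$, where $\vartheta$ is a Chevalley involution preserving $K$. When the two copies act on different factors of a product, we write the result as $(X\circ X',\rho\circ\rho')$.

\subsubsection{Finite area}
A \dfn{surface with area} is a compact oriented surface with a positive number attached to each connected component.

\begin{main}[Finite area]\label{A}
One can assign to every surface with area $\Sigma$ a hyperk\"ahler $G^{\pi_0(\partial\Sigma)}$-variety $\eta_G(\Sigma)$, up to isomorphism, with the following properties.
\begin{itemize}
\item[\textup{(i)}] The assignment is compatible with oriented diffeomorphisms that match the areas of components, and it sends disjoint unions to products.
\item[\textup{(ii)}] If $\Sigma'$ is obtained by gluing two boundary circles of $\Sigma$, then $\eta_G(\Sigma')$ is obtained from $\eta_G(\Sigma)$ by gluing the two corresponding copies of $G$.
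\item[\textup{(iii)}] The surface $C_n$ with area $a$ is sent to $(\Z_n,\rho_{n,a})$, and $\rho_{n,a}$ is hyperk\"ahler on the whole smooth locus of $\Z_n$.
\item[\textup{(iv)}] The cylinder and the disc of area $a$ receive the metrics of Kronheimer and Bielawski defined by Nahm's equations on an interval of length $a$.
\end{itemize}
\end{main}

Twisting the actions at incoming circles by $\vartheta$ turns gluing into reduction by the ordinary diagonal. Parts (i) and (ii) then say that $\eta_G$ is the monoidal functor proposed in \cite[\S5]{MT}. We prove Theorem \ref{A} in \S\ref{tqft}.

\subsubsection{Zero area}
The variety $\Z_n$ has a $\C^\times$-action that gives its symplectic form weight $2$. We call a potential \dfn{conical} if $\rho(t\cdot p)=|t|^2\rho(p)$ and $\rho>0$ away from the vertex.

\begin{main}[Zero area]\label{B}
Let $m,n\ge3$.
\begin{itemize}
\item[\textup{(i)}] There is a unique conical potential $\rho_n$ that makes $\Z_n$ a hyperk\"ahler $G^n$-variety. It is hyperk\"ahler on the whole smooth locus and invariant under permutations of the $n$ legs.
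\item[\textup{(ii)}] We have $\rho_m\circ\rho_n=\rho_{m+n-2}$.
\item[\textup{(iii)}] We have $\rho_{n,a}\to\rho_n$ pointwise as $a\to0$.
\end{itemize}
\end{main}

In particular, the hyperk\"ahler quotient of copies of $\Z_3$ prescribed by a pants decomposition does not depend on the decomposition. Parts (i) and (ii) are proved in \S\ref{cone}, and Part (iii) in \S\ref{move}.

Our potentials are continuous everywhere, and the gluing laws hold at every point. We do not prove that the potentials are smooth along the lower-dimensional symplectic leaves.

\subsection{Organization}
Sections \ref{alg} and \ref{pot} are preparatory. The first establishes the algebraic properties of $\Z_n$ that we need in all types, and the second discusses reduction of potentials and Nahm's equations. Section \ref{zero} constructs the cones, and Section \ref{fin} constructs the TQFT. A short list of notation follows.

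\section{Algebro-geometric preliminaries}\label{alg}
We recall the schemes $\Z_n$ in \S\ref{GKsec}, show that they are klt cones in \S\ref{fg}, and treat positive genus in \S\ref{genus}.

\subsection{The Ginzburg--Kazhdan construction}\label{GKsec}
Identify $\g$ with $\g^*$ by an invariant form $\langle\cdot,\cdot\rangle$ that is positive definite on $\kk$. Let $\sigma_1,\sigma_2,\sigma_3\in\kk$ span a principal $\mathfrak{su}(2)$, with $[\sigma_1,\sigma_2]=\sigma_3$ cyclically. Complete $e=\sigma_2+i\sigma_3$ and $h=2i\sigma_1$ to an $\mathfrak{sl}_2$-triple $(e,h,f)$. It determines a maximal torus and a Borel subgroup $T\subseteq B$, with Weyl group $W$, and the slice $\Sl=e+\g_f\cong\fc\coloneqq\g\git G$. We choose the Chevalley involution so that $\vartheta(e,h,f)=(-e,h,-f)$. Then $-\vartheta$ fixes $\Sl$ pointwise, and $\vartheta$ inverts the universal centralizer $\J\to\Sl$.

Let $\J_n$ be the kernel of multiplication on the $n$-fold fibre power of $\J$. For $n\geq1$ put
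\[
\Z_n^\circ=(G^n\times\Sl)/\J_n,\qquad A_n=\C[\Z_n^\circ],\qquad\Z_n=\Spec A_n,
\]
and put $\Z_0=\J$. The variety $\Z_n^\circ$ is smooth and has a symplectic form $\omega$ \cite[\S5.4]{CM1}. The group $G^n\rtimes\mathfrak S_n$ acts on it, with moment maps $\mu^{(k)}[g_1,\dots,g_n,y]=\Ad_{g_k}y$. The action
\[
t\cdot[g_1,\dots,g_n,y]=[g_1t^h,\dots,g_nt^h,t^2\Ad_{t^{-h}}y]
\]
grades $A_n$, and both $\omega$ and $\mu^{(k)}$ have degree $2$. We denote the grading derivation by $\xi_0$.

The moment map makes $\Z_n^\circ$ a $\J$-torsor over $\g_\reg\times_\fc\dots\times_\fc\g_\reg$. In particular, $\Z_n^\circ$ is affine over $\g_\reg^n$, and so it is the preimage of $\g_\reg^n$ in $\Z_n$. A subscript ``rs'' indicates the part of a variety over the regular semisimple locus of $\fc$.

\begin{thm}[{\cite{GK}; see \cite[\S5]{BFN2} and \cite{Ara,CM2}}]\label{GKthm}
We have $\Z_1=G\times\Sl$, and $\Z_2$ is $T^*G$ with one of its two actions twisted by $\vartheta$. For $m,n\ge1$, the scheme-theoretic gluing of $\Z_m$ and $\Z_n$ is isomorphic to $\Z_{m+n-2}$ as a graded Hamiltonian scheme.
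\end{thm}

After base change along $\ft\to\fc$, we may replace $y\in\Sl$ by $e+x$ with $x\in\ft$. The two are conjugate by a unique element of the lower unipotent subgroup. The centralizer of $e+x$ lies in $B$, and its projection to $T$ is an isomorphism when $x$ is regular.

\begin{lem}\label{inv}
\begin{itemize}
\item[\textup{(i)}] For $n\ge2$, the invariants in $A_n$ of the last $n-1$ copies of $G$ are the polynomials in $\mu^{(1)}$. Hence $A_n^{G^n}=\C[\fc]$ is Poisson commutative and vanishes in degree $2$, and the adjoint representation of each copy of $G$ occurs once in degree $2$.
\item[\textup{(ii)}] For $n\ge1$, every $G^n$-equivariant automorphism of $\Z_n$ that preserves the moment maps is the action of a central element.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) holds because $\Z_n^\circ/G^{n-1}=\g_\reg$, whose complement in $\g$ has codimension three. An automorphism as in Part (ii) is translation by a section of $\J$. The induced morphism $\ft\to T$ is constant, and its value at $0$ is central. The section is therefore central.
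\end{proof}

The centre of $G$ lies in $K$. By Part (ii), the choice of isomorphisms in Theorem \ref{GKthm} never affects a potential on $\Z_n$, $n\ge1$.

\subsection{Finite generation and singularities}\label{fg}
Let $n\ge3$. We adapt the filtration used for Coulomb branches in \cite[\S6]{BFN1}.

For a dominant weight $\lambda$, let $\Gamma_\lambda$ consist of the regular functions on $G\times\ft$ that transform by $\lambda$ under right translation by the centralizer of $e+x$. These are the sections of a line bundle $\mathcal O(\lambda)$ on $G\times^B\mathfrak b_\reg$, or equivalently on $\tilde\g=G\times^B\mathfrak b$. Broer \cite{Bro} shows that $\mathcal O(\lambda)$ has no higher cohomology on $T^*(G/B)$, and that its sections there are generated over $\C[\g]$ by $V_\lambda^*$. If $V_\lambda^*$ is placed in degree $0$, those sections have Hilbert series
\[
P_\lambda(t)=\sum_\nu\dim(V_\nu)\,m_\nu^\lambda(t^2),
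\]
where Lusztig's $q$-analogue $m_\nu^\lambda(q)$ is the graded multiplicity of $V_\nu^*$. It follows that $\Gamma_\lambda$ is free over $\C[\ft]$. It is generated over $\C[\g\times\ft]$ by the functions $\phi(gv_\lambda)$, where $\phi\in V_\lambda^*$ and $v_\lambda$ is a highest weight vector. These functions have degree $\lambda(h)$.

A simple reflection acts on $G\times\ft$ by $(g,x)\mapsto(g\exp(-\alpha(x)f_\alpha),s_\alpha x)$, where $[e,f_\alpha]=\alpha^\vee$. The stabilizer $W_\lambda$ therefore fixes our generators. Put
\[
R_\lambda=\C[\ft]^{W_\lambda},\qquad \Gamma'_\lambda=\Gamma_\lambda^{W_\lambda},\qquad
\delta_\lambda=\prod_{\alpha>0}\alpha^{\lambda(\alpha^\vee)}\in R_\lambda,\qquad
L_\lambda=\delta_\lambda^{-1}(\Gamma'_\lambda)^{\otimes n},
\]
with the tensor power taken over $R_\lambda$. The module $\Gamma'_\lambda$ is free over $R_\lambda$ and is generated by $V_\lambda^*$ over $R_\lambda[\g]$.

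Over $\ft_\rs$, any $F\in A_n$ splits into components $F_\nu$ under the action of $\J\cong T$. The set of weights that occur is $W$-stable. Order the weights by a generic linear function that is positive on positive roots. The largest weight $\lambda$ occurring in $F$ is then dominant, and we call $F_\lambda$ the \emph{leading term} of $F$. Leading terms multiply, and they form the associated graded ring $\gr A_n$.

\begin{lem}\label{lead}
We have $\gr A_n=\bigoplus_\lambda L_\lambda$.
\end{lem}

\begin{proof}
Near a general point of a wall $\alpha=0$, the element $e+x$ is $B$-conjugate to $x+e_\alpha$. The coordinate ring of its centralizer is obtained from that of $T\times\ft$ by adjoining $(e^\alpha-1)/\alpha$. The function $j\mapsto F(g_1j,g_2,\dots,g_n,x)$ lies in this ring, and so does its part $\sum_kF_{\lambda-k\alpha}e^{\lambda-k\alpha}$. By maximality of $\lambda$ and $W$-symmetry, only $0\le k\le\lambda(\alpha^\vee)$ can occur. If this part has a pole of order $N$ along the wall, its top polar coefficient is divisible by $(e^\alpha-1)^N$. Hence $N\le\lambda(\alpha^\vee)$. Thus $\delta_\lambda F_\lambda$ is regular. It is also $W_\lambda$-invariant, and so $F_\lambda\in L_\lambda$.

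The sum $\bigoplus L_\lambda$ has Hilbert series
\begin{equation}\label{hilb}
\sum_\lambda t^{(n-2)\lambda(h)}\operatorname{Hilb}(R_\lambda)\,P_\lambda(t)^n,
\end{equation}
whose coefficients are finite since $n\ge3$. By \cite[\S5]{BFN2}, $A_n$ is the equivariant cohomology of the $!$-restriction to the diagonal of $(\bigoplus_\nu\mathrm{IC}_\nu\otimes V_\nu^*)^{\boxtimes n}$, on the affine Grassmannian of the dual group. By Lusztig's description of the stalks of $\mathrm{IC}_\nu$, the $!$-restriction of this complex to the orbit indexed by $\lambda$ has Poincar\'e series $t^{(n-2)\lambda(h)}P_\lambda^n$. That orbit has equivariant cohomology $R_\lambda$. On each connected component all degrees have the same parity, so these contributions add. Thus $A_n$ also has Hilbert series \eqref{hilb}, and the inclusion is an equality.
\end{proof}

\begin{prop}\label{klt}
Let $n\ge3$ and write $\dim\Z_n^\circ=2d$.
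\begin{itemize}
\item[\textup{(i)}] The algebra $A_n$ is finitely generated and positively graded.
\item[\textup{(ii)}] The variety $\Z_n$ is normal and klt, and $\omega^d$ trivializes its canonical sheaf.
\item[\textup{(iii)}] Every $G^n$-invariant derivation of $A_n$ of degree zero is a multiple of $\xi_0$.
\end{itemize}
\end{prop}

\begin{proof}
The spaces $\delta_\lambda^{-1}(V_\lambda^*)^{\otimes n}$ multiply by the Cartan product. Together with the moment maps, they generate a finitely generated subalgebra of $\gr A_n$. The larger ring $\bigoplus\delta_\lambda^{-1}\Gamma_\lambda^{\otimes n}$ is obtained from this subalgebra by adjoining $\C[\ft]$, and so is finite over it. Hence $\gr A_n$ and $A_n$ are finitely generated. Positivity follows from \eqref{hilb}.

The ring $A_n$ is normal. The complement of $\Z_n^\circ$ has codimension at least two, because $\Z_n^\circ$ and $\Z_n$ have the same functions. Hence $\omega^d$ trivializes the canonical sheaf.

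Let $\mathcal T$ be the reduction of $(T^*(G/[B,B]))^n$ by the kernel of multiplication $T^n\to T$. It is symplectic, and it is a principal $T$-bundle over the smooth variety $\mathcal Y=\tilde\g\times_\ft\dots\times_\ft\tilde\g$. Over $\ft_\rs$ it agrees with $\Z_n\times_\fc\ft$, compatibly with volume forms. Extend a divisorial valuation centred on $\Z_n$ to $\C(\mathcal T)$; this preserves the sign of its log discrepancy. The extension has a centre on $\mathcal Y$, since $\mathcal Y\to\g^n$ is proper. Locally on $\mathcal Y$, compactify $\mathcal T$ to $\mathcal Y\times(\mathbb P^1)^{\dim T}$. The volume form has simple poles along the toric boundary. The log discrepancy is therefore positive unless the centre is a boundary stratum. In the latter case the centre dominates $\fc$, so the centre on $\Z_n$ meets the smooth locus, and the log discrepancy is again positive. This proves Part (ii).

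By Lemma \ref{inv}(i), a derivation as in Part (iii) rescales each $\mu^{(k)}$. The scalars agree, since $\langle\mu^{(k)},\mu^{(k)}\rangle$ does not depend on $k$. After subtracting a multiple of $\xi_0$, the derivation exponentiates to automorphisms as in Lemma \ref{inv}(ii). It is then zero.
\end{proof}

\subsection{Positive genus}\label{genus}
Let $\Z_{g,n}$ be obtained from $\Z_{n+2g}$ by gluing $g$ disjoint pairs of legs. Let $D$ be the zero set of the $G^g$-moment map in $(\Z_{n+2g})_\rs$. For a glued pair $(k,l)$, the moment map equation says that $g_k^{-1}\vartheta(g_l)$ centralizes $y$. Hence $D$ is smooth and irreducible. Since $\vartheta$ inverts $\J$, the stabilizer of each point of $D$ is a maximal torus of $G^g$. The same description identifies $(\Z_{g,n})_\rs$ with $(\Z_n)_\rs$.

\begin{prop}\label{irr}
The variety $\Z_{g,n}$ is irreducible.
\end{prop}

\begin{proof}
We may assume $g\ge1$. If $(g,n)=(1,0)$, the closed orbits are represented by commuting semisimple pairs in $G\times\g$. These can be conjugated into $T\times\ft$, which proves the claim.

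Otherwise $n+2g\ge3$. Let $\mathfrak a$ be the ideal generated by the moment map. We claim that $(L_\lambda/\mathfrak aL_\lambda)^{G^g}$ injects into $\C[D\times_\fc\ft]$. Consider one glued pair of factors $\Gamma'_\lambda\otimes\Gamma'_\lambda$. Modulo $\mathfrak a$, polynomials on $\g$ can be moved from the second factor to the first. After the twist by $\vartheta$, the invariants are therefore a quotient of $(\Gamma'_\lambda\otimes V_\lambda)^G$. Since $m_\lambda^\lambda=1$, this $R_\lambda$-module is generated by the invariant pairing of $g_kv_\lambda$ with $g_lv_\lambda$. On $D\times_\fc\ft$ these are extremal vectors of opposite weights for the stabilizer, so their pairing never vanishes. The variables of the unglued legs are unconstrained, and the claim follows.

Suppose that a $G^g$-invariant function $F$ vanishes on $D$. Its leading term also vanishes there, since $D$ is $\J$-stable. By the claim, we can cancel this leading term with an invariant element of $\mathfrak a$. Induction gives $F\in\mathfrak a$. Thus $\C[\Z_{g,n}]$ embeds in the domain $\C[D]$.
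\end{proof}

\section{Potentials and their reductions}\label{pot}
In \S\ref{KN} we check that \eqref{red} is the hyperk\"ahler quotient, by standard Kempf--Ness arguments. In \S\ref{nahm} we recall the potentials on the cylinder and the disc.

\subsection{Reduction}\label{KN}
Where $\rho$ is hyperk\"ahler, we write the three real moment maps as $\mu_1,\mu_2,\mu_3$. The holomorphic moment map is $\mu=\mu_2+i\mu_3$, and
\begin{equation}\label{deriv}
\frac{d}{ds}\Big|_{0}\rho(e^{is\zeta}p)=\pm2\langle\mu_1(p),\zeta\rangle,\qquad
\frac{d^2}{ds^2}\Big|_{0}\rho(e^{is\zeta}p)=2|\zeta_p|^2,
\end{equation}
where the sign depends only on conventions.

Retain the notation of \eqref{red}, and let $q:\mu'^{-1}(0)\to\bar X$ be the quotient map. Let $\mathcal K$ be the set of points of $\mu'^{-1}(0)$ that minimize $\rho$ on their $H'$-orbits. Where $\rho$ is hyperk\"ahler, $\mathcal K$ is the common zero set of the three real moment maps of $H'_c$.

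\begin{prop}\label{KNprop}
\begin{itemize}
\item[\textup{(i)}] The map $\mathcal K/H_c'\to\bar X$ is a homeomorphism, and $\bar\rho$ is a potential for the factors of $H$ that commute with $H'$. Reduction by a product can be done in stages.
\item[\textup{(ii)}] Let $U\subseteq\bar X$ be open, and suppose that $\rho$ is hyperk\"ahler near $q^{-1}(U)$. Assume that $H'$ acts freely on $q^{-1}(U)$, or that $q^{-1}(U)$ is smooth and all its stabilizers are maximal tori. Then $\bar\rho$ is hyperk\"ahler on $U$ and defines the quotient metric.
\end{itemize}
\end{prop}

\begin{proof}
Let $p\in\mu'^{-1}(0)$. The Hilbert--Mumford criterion gives $\zeta\in\Lie(H'_c)$ such that $e^{is\zeta}p$ converges, as $s\to\infty$, to a point of the closed orbit over $q(p)$. By (P2), $\rho$ strictly decreases along this curve unless the curve is constant. Hence $\mathcal K$ meets only closed orbits, and $\bar\rho(q(p))=\inf_{H'p}\rho$. By (P1), (P2), and the polar decomposition, $\mathcal K$ meets each fibre of $q$ in exactly one $H'_c$-orbit.

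The function $\bar\rho$ is lower semicontinuous by (P1). It is upper semicontinuous because $\bar\rho\circ q$ is so and $q$ is a topological quotient map \cite{Nee}. Thus $\mathcal K$ is closed and proper over $\bar X$, which gives the homeomorphism. A germ of a holomorphic disc in $\bar X$ lifts through $q$ after a ramified cover. The Kiselman--Loeb minimum principle \cite{Loe} then shows that $\bar\rho$ is plurisubharmonic.

Condition (P1) is clearly inherited. For (P2), suppose that $\bar\rho(e^{is\zeta}z)$ is affine on $[0,1]$. Minimizers over the two endpoints can be chosen of the form $p$ and $e^{i(\zeta+\zeta')}p$, with $\zeta'\in\Lie(H'_c)$. The convex function $\rho(e^{is(\zeta+\zeta')}p)$ lies above our affine function and agrees with it at the endpoints. It is therefore affine, and both curves are constant. Reduction in stages amounts to iterating invariants and minima.

The free case of Part (ii) is \cite[\S3]{HKLR}. In the other case, let $S$ be a maximal torus of $H_c'$ and put $F=q^{-1}(U)^S$. On the $S$-fixed locus, the moment maps take values in $\Lie(S)$ and are locally constant. Hence $F$ is open in this locus and is a hyperk\"ahler submanifold. By \eqref{deriv}, it lies in $\mathcal K$. The map $F\to U$ is a Poisson covering with the Weyl group as deck group, and $\bar\rho$ pulls back to $\rho|_F$.
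\end{proof}

\subsection{The cylinder and the disc}\label{nahm}
Consider $\kk$-valued solutions on an interval of length $a$ to Nahm's equations
\[
\dot T_1+[T_0,T_1]+[T_2,T_3]=0\quad\text{and cyclic permutations},
\]
modulo gauge transformations that are trivial at both ends. If $\dot\gamma=-(T_0+iT_1)\gamma$, then $T_2+iT_3=\Ad_\gamma x$ for a constant $x\in\g$.

For solutions that are regular on $[0,a]$, take $\gamma(0)=1$. The map $T\mapsto(\gamma(a),x)$ identifies the moduli space with $T^*G=G\times\g$ \cite{Kro}. For solutions with poles $T_u\sim\sigma_u/s$ at $s=0$, normalize $\gamma$ by $\gamma(s)s^{h/2}\to1$ and $x\in\Sl$. The same map then identifies the moduli space with $G\times\Sl$ \cite{Bi1}. In both cases the $L^2$-metric is hyperk\"ahler. Let $\kappa_a$ and $\nu_a$ be the functions on $\Z_2$ and $\Z_1$, respectively, given by
\begin{equation}\label{energy}
\int_0^a\big(|T_1|^2+\tfrac12|T_2|^2+\tfrac12|T_3|^2\big)\,ds.
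\end{equation}
In the second case $T_u=\sigma_u/s+O(s)$ in a gauge with $T_0=0$ near $0$. The integrand is then $c/s^2+O(1)$ for a fixed constant $c$, and we take the finite part of the integral.

\begin{prop}\label{nahmprop}
The functions $\kappa_a$ and $\nu_a$ are everywhere hyperk\"ahler potentials, and $\kappa_a$ is symmetric in its two legs. Moreover,
\begin{gather}
\kappa_a\circ\kappa_b=\kappa_{a+b},\qquad \nu_a\circ\kappa_b=\nu_{a+b},\label{semi}\\
\kappa_a(t\cdot p)=|t|^2\kappa_{|t|^2a}(p),\qquad\nu_a(t\cdot p)=|t|^2\nu_{|t|^2a}(p),\label{scale}\\
\partial_a\kappa_a=\tfrac12|T_2|^2+\tfrac12|T_3|^2-|T_1|^2.\label{HJ}
\end{gather}
\end{prop}

\begin{proof}
The expression \eqref{energy} is a gauge-invariant K\"ahler potential on the flat space of quadruples. Its derivative along imaginary gauge transformations is the first Nahm equation. It therefore descends to a K\"ahler potential on the quotient; compare \cite{DS}. In the presence of a pole, one uses variations of order $O(s)$ and gauge transformations $1+O(s^2)$, so that no boundary term appears. For the cylinder this gives Donaldson's variational formula \cite{Don}
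\begin{equation}\label{var}
\kappa_a(g,x)=\min_{\gamma(0)=1,\ \gamma(a)=g}\int_0^a\big(|\dot\gamma|^2+\tfrac12|\Ad_\gamma x|^2\big)\,ds,
\end{equation}
where $|\dot\gamma|$ is the speed in $K\backslash G$. This shows that $\kappa_a$ is proper, and reversing paths shows that it is symmetric. Equation \eqref{HJ} is the Hamilton--Jacobi equation of \eqref{var}; its right-hand side does not depend on $s$.

On $\Z_1$, the vector field of $\zeta\in\kk$ is represented by an infinitesimal gauge transformation $\psi$ with $\psi(0)=0$ and $\psi(a)=\zeta$. Its squared norm is at least $\int|\dot\psi+[T_0,\psi]|^2\ge|\zeta|^2/a$. By \eqref{deriv}, $\nu_a$ is uniformly convex along geodesics of $K\backslash G$, which gives (P1). Finally, \eqref{semi} comes from concatenating solutions, and \eqref{scale} from rescaling $s$ and rotating $T_2+iT_3$.
\end{proof}

\section{Main construction: zero area version}\label{zero}
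We list the results on Ricci-flat cones that we use in \S\ref{fano}, and prove two analytic lemmas in \S\ref{boch}. They lead to the K-polystability of $\Z_n$ in \S\ref{stab}. The potentials $\rho_n$ and their gluing law are obtained in \S\ref{cone}.

\subsection{Preliminaries on Fano cones}\label{fano}
Our \dfn{Fano cones} $(C,\xi)$ are normal affine klt varieties of dimension $2d$ with an action of a torus $\TT$. Here $\xi$ is a real cocharacter that grades $\C[C]$ positively. We require a nowhere vanishing top form $\Omega$ on $C_\reg$, and we scale $\xi$ so that $\Omega$ has weight $2d$. A \dfn{Calabi--Yau potential} is a plurisubharmonic function $\rho$, with $\log\rho$ locally bounded away from the vertex, such that
\[
\rho(e^{z\xi}p)=|e^z|^2\rho(p)\quad(z\in\C),\qquad(\ddb\rho)^{2d}=\mathrm{const}\cdot\Omega\wedge\bar\Omega.
\]
Let $Z$ be the union of the singular locus and the vertex. Choose homogeneous generators $f_k$ of its ideal and put $\Psi=\log\sum|f_k|^2$.

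Suppose that $X\subseteq\C^N$ is an equivariant embedding for a reductive group $H$, and that $t^\theta$ is a one-parameter subgroup of $\mathrm{GL}_N$ commuting with $H$. If the flat limit $Y=\lim_{t\to0}t^{-\theta}X$ is normal, we call it an \dfn{$H$-equivariant degeneration}. We use the following results.

\begin{itemize}
\item[(F1)] The vertex of a Fano cone $\Spec A$ carries a valuation $v$, invariant under all automorphisms fixing the vertex, such that $\gr_vA$ is finitely generated and the grading by $v$ makes $\Spec\gr_vA$ a K-semistable Fano cone. This is the stable degeneration theorem \cite{XZ}.
\item[(F2)] A K-semistable Fano cone has a $\TT$-equivariant degeneration to a K-polystable one \cite{LWX}. If $\xi$ generates a $\C^\times$-action, this can be chosen equivariant for any given reductive group commuting with $\xi$ \cite{Zhu}.
\item[(F3)] A K-polystable Fano cone has a Calabi--Yau potential \cite{Li,HL,BLXZ}. It is smooth on $C_\reg$, where it equals $r^2/2$ for a Ricci-flat K\"ahler cone metric. On bounded sets, this metric and its inverse are $O(e^{-N\Psi})$ relative to an ambient Euclidean metric, for some $N$. The upper bound is the Laplacian estimate used to prove smoothness; see \cite[Appendix B]{BBEGZ}, and \cite{Ngh} for irrational $\xi$. The lower bound follows from the Monge--Amp\`ere equation.
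\item[(F4)] If $\xi$ generates a $\C^\times$-action, Calabi--Yau potentials correspond, up to scale, to K\"ahler--Einstein currents $\ddb\log\rho$ on the log Fano quotient. The potentials are continuous \cite{BBEGZ,GGZ}, and the currents dominate a K\"ahler form \cite{CC}. When such potentials exist, the graded automorphism group is reductive, its identity component acts transitively on them, and their stabilizers are its maximal compact subgroups \cite[\S5]{BBEGZ}.
\end{itemize}

\subsection{A Bochner inequality}\label{boch}
Let $C$ be a Fano cone with a Calabi--Yau potential, and write $E=r\partial_r$. Choose a smooth function $\chi:\R\to[0,1]$ that vanishes on $(-\infty,-2]$ and equals $1$ on $[-1,\infty)$. Put $\chi_j=\chi(\Psi/j)$. We claim that, on bounded sets,
\begin{equation}\label{cut}
\int\big(|\Delta\chi_j|+|\nabla\chi_j|^2\big)=o(1/j).
\end{equation}

To see this, consider the locally finite measure $\mathsf m=\ddb\Psi\wedge(\ddb\rho)^{2d-1}$ on a log resolution of the ideal of $Z$; see \cite[Ch.~III]{Dem} for such products. There $\ddb\Psi$ is the sum of a smooth form and a divisor. The smooth part contributes no mass over $Z$, since $\rho$ is locally bounded. The divisor contributes none either, since its image has dimension at most $2d-2$. Thus $\mathsf m$ is a constant multiple of $\Delta\Psi\,d\mathrm{vol}$ on $C\setminus Z$, extended by zero.

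Now take a smooth convex function $b$ that equals the identity on $[-\frac12,\infty)$, is constant on $(-\infty,-3]$, and has $b''>0$ on $[-2,-1]$. The functions $jb(\Psi/j)$ decrease to $\Psi$. Their Laplacians
\[
b'(\Psi/j)\Delta\Psi+j^{-1}b''(\Psi/j)|\nabla\Psi|^2
\]
therefore converge weakly to $\Delta\Psi$. The first summand already has this limit, so the second tends to zero in $L^1_{\mathrm{loc}}$. Also $\int_{\{\Psi<-j\}}\Delta\Psi\to0$ on bounded sets. These two facts give \eqref{cut}.

The next lemma is a conical form of the Bochner principle; compare \cite{GGK}.

\begin{lem}\label{bochner}
Let $\tau\ne0$ be an algebraic section of $T^{\otimes p}\otimes(T^*)^{\otimes q}$ over $C_\reg$, of $\xi$-weight $w$. Then $w\ge q-p$, and $\tau$ is parallel if equality holds.
\end{lem}

\begin{proof}
Suppose that $\beta=w-q+p\le0$. The functions $\varphi=r^{-2\beta}|\tau|^2$ and $u=\log(1+\varphi)$ do not depend on $r$. Ricci-flatness gives $\Delta|\tau|^2=2|\nabla\tau|^2$, and $\Delta\log|\tau|\ge0$ where $\tau\neq0$. Hence
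\[
\Delta u\ge-2\beta\,\frac{\varphi}{1+\varphi}\,\Delta\log r,\qquad\text{and}\qquad
\Delta u\ge\frac{2|\nabla\tau|^2}{(1+\varphi)^2}\ \text{ if }\beta=0.
\]
Since $\Delta\log r>0$, it suffices to prove that the non-negative function $\Delta u$ vanishes. For a bump function $\phi(r)\ge0$ supported away from $r=0$, we have
\[
\int\phi\chi_j\Delta u=\int u\chi_j\Delta\phi+2\int u\,\phi'\,\partial_r\chi_j+\int u\phi\,\Delta\chi_j .
\]
By (F3), $u=O(1+|\Psi|)$. The first term on the right tends to $\int u\Delta\phi$, which vanishes because $u$ does not depend on $r$. The other two terms are supported on $\{-2j\le\Psi\le-j\}$. On this set $u=O(j)$, and its volume in the support of $\phi$ tends to zero. Since $\partial_r\Psi$ is bounded there, the second term tends to zero. So does the third, by \eqref{cut}.
\end{proof}

\begin{lem}\label{factor}
Assume that $\xi$ generates a $\C^\times$-action, and let $TC_\reg=T'\oplus T''$ be an orthogonal splitting into parallel complex subbundles. At a general point, $(T')^*$ is spanned by the differentials of homogeneous regular functions annihilated by $T''$.
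\end{lem}

\begin{proof}
Write $E=E'+E''$. Since $\nabla E=\mathrm{id}$, the tensors $\nabla E'$ and $\nabla E''$ are the two projections. Thus $E'$ and $E''$ are commuting holomorphic vector fields, and they define degree-zero derivations of $\C[C]$. We have $2\rho=|E'|^2+|E''|^2$. The flow of each field rescales its own summand and preserves the other, while the flows of $iE'$ and $iE''$ preserve $\rho$. As $\rho$ is proper, the two derivations are semisimple with non-negative real eigenvalues.

The backward flows of $E''$ and $E'$ therefore converge to retractions $p'$ and $p''$ of $C$, and $\rho=\rho\circ p'+\rho\circ p''$. It follows that the positive-degree elements of $\ker E''$ and $\ker E'$ have only the vertex as a common zero. They define a finite map, so their differentials span the general cotangent space.

By symmetry, it remains to show that $T''$ annihilates any $F\in\ker E''$. Let $V$ be the $T''$-component of $\nabla F$. It is divergence-free because $F$ is holomorphic, and $V(r)=0$ because $E''F=0$. With $\phi$ as above, integration by parts and Cauchy--Schwarz give
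\[
\int\phi\chi_j^2|V|^2\le4\int\phi|F|^2|\nabla\chi_j|^2\longrightarrow0.\qedhere
\]
\end{proof}

\subsection{K-polystability}\label{stab}
Fix $n\ge3$, and put $X=\Z_n$ and $H=(G^n\rtimes\mathfrak S_n)\times\C^\times$. By Proposition \ref{klt}, $(X,\xi_0)$ is a Fano cone with $\Omega=\omega^d$.

Consider a degeneration $Y=\lim t^{-\theta}X$. A non-zero algebraic tensor $\tau$ on $X_\reg$ pulls back by $t^\theta$ to the fibres with $t\ne0$. There is a unique integer $\ord\tau$ such that $t^{-\ord\tau}$ times this family extends to a non-zero tensor $\ini\tau$ on $Y_\reg$. The tensor $\ini\tau$ has $\theta$-weight $\ord\tau$. Orders are superadditive under products and contractions. The form $\ini\Omega$ vanishes nowhere, since the extended family has no zeros in codimension one. The same remarks apply to degenerations of any Fano cone.

If the degeneration is $H$-equivariant, then $\C[Y]$ is the associated graded ring of $A_n$ for $\ord$. In particular, it is isomorphic to $A_n$ as an $H$-module.

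\begin{lem}\label{noham}
Let $Y$ be an $H$-equivariant degeneration of $X$. Let $\beta$ be a closed $G^n$-invariant $2$-form of degree $2$ on $Y_\reg$. If $V$ is a $G^n$-invariant vector field of degree zero with $\mathcal L_V\beta=c\beta$, then $V-\frac c2\xi_0\in\ker\beta$.
\end{lem}

\begin{proof}
The $1$-form $\alpha=\beta(V-\frac c2\xi_0,\cdot)$ is closed of degree $2$, so $2\alpha=d(\alpha(\xi_0))$. The function $\alpha(\xi_0)$ is $G^n$-invariant of degree $2$, and it vanishes by Lemma \ref{inv}(i).
\end{proof}

\begin{prop}\label{ss}
The Fano cone $(X,\xi_0)$ is K-semistable.
\end{prop}

\begin{proof}
Let $(Y,\xi)$ be given by (F1), and let $\TT$ be the torus whose character lattice is the value group of $v$. Thus $\xi$ is injective on characters. Lift generators of $\gr_vA_n$ to $A_n$ in an $H$-equivariant way. The ideal of $Y$ is then the initial ideal of $X$ for the weight $\xi$, and hence for all nearby real cocharacters of $\TT$. Every integral cocharacter $\theta$ with direction near that of $\xi$ thus exhibits $Y$ as an $H$-equivariant degeneration.

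Let $\varpi$ be the $\TT$-weight of the volume form on $Y$, and let $\lambda$ be a $\TT$-weight of the module of $2$-forms on $Y_\reg$. Taking initial forms along the degeneration in (F2) gives a non-zero $2$-form of weight $\lambda$ on a K-polystable cone. By Lemma \ref{bochner}, $\lambda(\xi)\ge2$, that is, $(d\cdot\lambda-\varpi)(\xi)\ge0$. The inequality is strict unless $d\cdot\lambda=\varpi$. The module of $2$-forms is finitely generated, so we can choose $\theta$ such that
\[
d\cdot\lambda(\theta)>\varpi(\theta)\qquad\text{for all of its weights with }d\cdot\lambda\ne\varpi .
\]
On the other hand, $d\cdot\ord\omega\le\ord\omega^d=\varpi(\theta)$. It follows that $\ini\omega$ has pure weight $\varpi/d$ and that equality holds. Hence $(\ini\omega)^d=\ini\Omega$, and $\ini\omega$ is symplectic of $\xi$-weight $2$. Lemma \ref{noham} gives $\xi=\xi_0$ on $Y$. This means that $v$ is proportional to the degree on homogeneous elements, so $Y=X$.
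\end{proof}

\begin{prop}\label{ps}
The Fano cone $(X,\xi_0)$ is K-polystable.
\end{prop}

\begin{proof}
By (F2), there is an $H$-equivariant degeneration $C=\lim t^{-\theta}X$ to a K-polystable cone. By (F3) and (F4), $C$ has a Calabi--Yau potential that is invariant under $K^n\rtimes\mathfrak S_n$ and the circle generated by $\theta$. Let $\Pi=\omega^{-1}$ be the Poisson bivector of $X$, and set
\[
k=\ord\omega,\qquad l=-\ord\Pi.
\]
Then $k\le l$, and $\ini\omega$ is non-degenerate if $k=l$. In that case Lemma \ref{noham} gives $\theta=\frac k2\xi_0$ on $C$, so $C\cong X$. We assume $k<l$ and derive a contradiction.

Both $\ini\omega$ and $\ini\Pi$ are parallel, by Lemma \ref{bochner}. Put $\beta_k=\ini\omega$. Let $\beta_l$ be the $2$-form that inverts $\ini\Pi$ on its image and vanishes on the orthogonal complement. For $c\in\{k,l\}$, the form $\beta_c$ is non-zero, parallel, and $G^n\rtimes\mathfrak S_n$-invariant. It has degree $2$ and $\theta$-weight $c$. Let $B_c$ be the algebra of regular functions annihilated by $\ker\beta_c$.

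The representation $\g^n$ of $G^n\rtimes\mathfrak S_n$ is irreducible, so all non-zero components of the moment map on $X$ have the same order $w$. By Lemma \ref{inv}(i), their initial forms span the only copy of $\g^n$ in degree $2$ of $\C[C]$. The map $\zeta\mapsto\beta_c(\xi_0,\zeta)$ sends $\g^n$ equivariantly to functions of degree $2$ and $\theta$-weight $c$. It therefore vanishes if $c\ne w$. Differentiating shows that $\g^n$ then acts by vector fields in $\ker\beta_c$. Thus
\begin{equation}\label{Binv}
B_c\subseteq\C[C]^{G^n}\qquad\text{if }c\ne w.
\end{equation}

The $G^n$-invariants on $X$ commute for $\Pi$, so those on $C$ commute for $\ini\Pi$. By Lemma \ref{factor}, the elements of $B_l$ do not all commute for $\ini\Pi$. Hence $w=l$, and \eqref{Binv} applies to $c=k$.

Lemma \ref{factor} provides a non-zero homogeneous $F\in B_k$ of degree $N>0$. Its $\theta$-weight is $kN/2$, by Lemma \ref{noham}. It is also the initial form of a $G^n$-invariant of degree $N$ on $X$. Such an invariant is a polynomial of degree $N/2$ in the moment map, so its order is at least $wN/2>kN/2$. This is the desired contradiction.
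\end{proof}

\subsection{The conical potentials}\label{cone}

\begin{thm}[Theorem \ref{B}(i)]\label{exist}
For $n\ge3$, there is a unique conical potential $\rho_n$ on $\Z_n$ that is hyperk\"ahler on a dense Zariski-open set. It is $\mathfrak S_n$-invariant and hyperk\"ahler on the whole smooth locus.
\end{thm}

\begin{proof}
Proposition \ref{ps}, (F3), and (F4) give a continuous $K^n$-invariant Calabi--Yau potential $\rho$, with metric $\mathsf g$. The form $\omega$ is parallel by Lemma \ref{bochner}. Define $J$ by $\mathsf g(J\cdot,\cdot)=\operatorname{Re}\omega$. This endomorphism is parallel, skew, invertible, and complex antilinear. The holomorphic vector field $J^2E$ is $G^n$-invariant of degree zero, so it is a multiple of $E$ by Proposition \ref{klt}(iii). Differentiating shows that $J^2$ is a negative scalar. After rescaling $\rho$, we have $J^2=-1$ and $\rho$ is hyperk\"ahler.

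Condition (P1) holds because $\rho$ is proper. Suppose that $\rho(e^{is\zeta}p)$ is affine on an interval, where $p$ is not the vertex. Its logarithm is convex, so it is constant on that interval, and hence on a strip in the complex $s$-plane. The K\"ahler--Einstein current dominates a K\"ahler form, so this strip maps into one $\C^\times$-orbit. It has constant modulus there, and so is mapped to a point. This proves (P2).

Let $\rho'$ be another potential as in the statement. The Monge--Amp\`ere measure of a locally bounded function does not charge proper subvarieties, so $\rho'$ is a Calabi--Yau potential. By (F4) and the polar decomposition, $\rho'=\rho\circ e^{i\zeta}$ for a unique $\zeta$ in the Lie algebra of the stabilizer of $\rho$. Uniqueness makes $\zeta$ invariant under $K^n$, and hence a multiple of $\xi_0$. Thus $\rho'$ is a multiple of $\rho$, and the hyperk\"ahler condition forces $\rho'=\rho$. Invariance under $\mathfrak S_n$ follows.
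\end{proof}

\begin{thm}[Theorem \ref{B}(ii)]\label{glue0}
We have $\rho_m\circ\rho_n=\rho_{m+n-2}$ for all $m,n\ge3$.
\end{thm}

\begin{proof}
By Theorem \ref{GKthm} and Proposition \ref{KNprop}(i), the left-hand side is a conical potential on $\Z_{m+n-2}$. Over $\fc_\rs$, both factors are smooth and the glued copy of $G$ acts freely. The potential is therefore hyperk\"ahler over $\fc_\rs$, by Proposition \ref{KNprop}(ii). Now apply the uniqueness in Theorem \ref{exist}.
\end{proof}

\section{Main construction: finite area version}\label{fin}
Define potentials on the varieties $\Z_n$ by
\[
\rho_{0,a}=\nu_{a/2}\circ\nu_{a/2},\qquad\rho_{1,a}=\nu_a,\qquad\rho_{2,a}=\kappa_a,\qquad\rho_{n,a}=\rho_n\circ\kappa_a\quad(n\ge3).
\]
We show in \S\ref{move} that the last formula does not depend on the leg used. In \S\ref{cap} we identify a capped pair of pants with the cylinder, and in \S\ref{tqft} we assemble the TQFT.

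\subsection{Moving area between legs}\label{move}
Gluing $T^*G$ to a Hamiltonian variety returns the same variety. If $T^*G=G\times\g$ has a potential $\epsilon$ that is invariant under rotation of the fibres, the effect on a potential $\rho$ is
\begin{equation}\label{lax}
(\rho\circ\epsilon)(p)=\min_{g\in G}\big(\rho(gp)+\epsilon(g,\mu(p))\big).
\end{equation}

\begin{lem}\label{approx}
Let $\epsilon_1$ be a smooth potential on $T^*G$ that is invariant under rotation of the fibres. Assume that $\epsilon_1(g,0)\ge0$, with equality exactly when $g\in K$. Put $\epsilon_a(g,x)=a^{-1}\epsilon_1(g,ax)$. Then $\rho\circ\epsilon_a\to\rho$ pointwise as $a\to0$, for every potential $\rho\ge0$.
\end{lem}

\begin{proof}
The sub-mean value inequality gives $\epsilon_1(g,x)\ge\epsilon_1(g,0)\ge0$. The differential of $\epsilon_1$ therefore vanishes at $(1,0)$, and so $\epsilon_a(1,x)\to0$. Taking $g=1$ in \eqref{lax} gives $\limsup\rho\circ\epsilon_a\le\rho$. We also have $\epsilon_a(g,x)\ge\epsilon_1(g,0)/a$, and $\epsilon_1(\cdot,0)$ is proper by (P1). The minimizers in \eqref{lax} thus approach $K$, and continuity of $\rho$ gives the opposite inequality.
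\end{proof}

By \eqref{scale} and \eqref{var}, the lemma applies to $\kappa_a$. This proves Theorem \ref{B}(iii).

\begin{lem}\label{casimir}
On the smooth locus of $(\Z_n,\rho_n)$, the function
\[
c_k=\tfrac12|\mu_2^{(k)}|^2+\tfrac12|\mu_3^{(k)}|^2-|\mu_1^{(k)}|^2
\]
does not depend on the leg $k$.
\end{lem}

\begin{proof}
Let $I_1,I_2,I_3$ be the complex structures, and let $\zeta\in\kk^n$. The functions $\langle\mu_u,\zeta\rangle$ are homogeneous of degree $2$ and have differentials $\pm\mathsf g(I_u\zeta,\cdot)$. They therefore equal $\pm\frac12\mathsf g(I_u\zeta,E)$. We also have $\mathsf g(\zeta,E)=0$. It follows that the vector fields $I_vE$ act on the triple $(\mu_1,\mu_2,\mu_3)$ by the infinitesimal rotations of $\R^3$.

Consider the traceless symmetric matrices $Q$ for which $\sum Q_{uv}\langle\mu_u^{(k)},\mu_v^{(k)}\rangle$ does not depend on $k$. They form a subrepresentation of the irreducible five-dimensional representation of $\mathfrak{so}(3)$. It contains $\operatorname{diag}(0,1,-1)$, because the holomorphic Casimirs $\langle\mu^{(k)},\mu^{(k)}\rangle$ agree. It therefore contains $\operatorname{diag}(-1,\frac12,\frac12)$.
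\end{proof}

\begin{prop}\label{legs}
For $n\ge3$, the potential $\rho_n\circ\kappa_a$ does not depend on the leg to which the cylinder is glued. In particular, it is $\mathfrak S_n$-invariant.
\end{prop}

\begin{proof}
By continuity it suffices to consider a smooth point $p$, and by symmetry the first two legs. For $a,b>0$ put
\[
\Phi(a,b)=\min_{g_1,g_2\in G}\Big(\rho_n((g_1,g_2)p)+\kappa_a(g_1,\mu^{(1)}(p))+\kappa_b(g_2,\mu^{(2)}(p))\Big).
\]
By \eqref{deriv}, the minimum is attained at a unique non-degenerate point of $(K\backslash G)^2$. Hence $\Phi$ is smooth, and its partial derivatives are $\partial_a\kappa_a$ and $\partial_b\kappa_b$ evaluated at the minimizer.

At the minimizer all three real moment map equations hold. Put $p'=(g_1,g_2)p$. The endpoint values of $T_1,T_2,T_3$ on the $k$th cylinder then have the same norms as $\mu_1^{(k)}(p'),\mu_2^{(k)}(p'),\mu_3^{(k)}(p')$. By \eqref{HJ} and Lemma \ref{casimir},
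\[
\partial_a\Phi=c_1(p')=c_2(p')=\partial_b\Phi .
\]
Thus $\Phi$ depends only on $a+b$, and so $\Phi(a,b)=\Phi(b,a)$. Let $b\to0$ and apply Lemma \ref{approx}.
\end{proof}

\subsection{Capping a pair of pants}\label{cap}

\begin{prop}\label{capping}
We have $\rho_3\circ\nu_a=\kappa_a$.
\end{prop}

\begin{proof}
Put $\epsilon_a=\rho_3\circ\nu_a$, a potential on $\Z_2=T^*G$. By Theorem \ref{GKthm}, the scheme $(\mu^{(3)})^{-1}(\Sl)\subseteq\Z_3$ is $T^*G$. Since $G\times\Sl\to\g$ is smooth, the $G$-saturation of this scheme lies in the smooth locus of $\Z_3$. The action on $\Z_1$ is free, so $\epsilon_a$ is smooth by Proposition \ref{KNprop}(ii).

Since $\rho_3$ is conical, \eqref{scale} shows that $\epsilon_a$ is invariant under rotation of the fibres and that $\epsilon_a(g,x)=a^{-1}\epsilon_1(g,ax)$. Proposition \ref{legs} lets us move a cylinder from a free leg to the capped leg. With \eqref{semi}, this gives
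\begin{equation}\label{shift}
\kappa_b\circ\epsilon_a=\epsilon_{a+b}.
\end{equation}

By (P1) and (P2), the function $\epsilon_1(\cdot,0)$ attains its minimum $e_0$ on exactly one coset $Kg$. This coset is invariant under right translation by $K$, so it is $K$ itself. Now $\kappa_b$ is non-negative and vanishes on $K\times\{0\}$. Evaluating \eqref{shift} at $(1,0)$ by means of \eqref{lax} therefore gives
\[
\frac{e_0}{a}=\frac{e_0}{a+b}.
\]
Hence $e_0=0$, and Lemma \ref{approx} applies to $\epsilon_a$. Letting $a\to0$ in \eqref{shift}, we obtain $\kappa_b=\epsilon_b$.
\end{proof}

\subsection{The hyperk\"ahler TQFT}\label{tqft}

\begin{thm}\label{genus0}
The potentials $\rho_{n,a}$ are $\mathfrak S_n$-invariant and hyperk\"ahler on the smooth locus of $\Z_n$. For all $m,n\ge1$ and $a,b>0$,
\[
\rho_{m,a}\circ\rho_{n,b}=\rho_{m+n-2,\,a+b}.
\]
\end{thm}

\begin{proof}
Invariance follows from Propositions \ref{nahmprop} and \ref{legs}. Smoothness follows from Theorem \ref{exist} and Propositions \ref{KNprop}(ii) and \ref{nahmprop}, because each single copy of $G$ acts freely on $\Z_1$ and $\Z_2$.

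If $m=2$ or $n=2$, the gluing law follows from \eqref{semi}. If $m,n\ge3$, move both cylinders to a free leg by Proposition \ref{legs}, and apply Theorem \ref{glue0}. If $m\ge3$ and $n=1$, we must compute $\rho_m\circ\nu_{a+b}$. For $m=3$ this is Proposition \ref{capping}. For $m\ge4$ we have
\[
\rho_m\circ\nu_{a+b}=\rho_{m-1}\circ\rho_3\circ\nu_{a+b}=\rho_{m-1}\circ\kappa_{a+b}.
\]
Finally, computing $\nu_a\circ\kappa_c\circ\nu_b$ in two ways shows that $\nu_a\circ\nu_b$ depends only on $a+b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\Sigma$ be connected of genus $g$ and area $a$, with $n$ boundary circles. Define $\eta_G(\Sigma)$ by gluing $g$ pairs of legs of $(\Z_{n+2g},\rho_{n+2g,a})$, and extend to disconnected surfaces by taking products. By $\mathfrak S_{n+2g}$-invariance, the result depends neither on the pairs chosen nor on the labelling of the boundary. This gives Part (i).

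The underlying variety $\Z_{g,n}$ is irreducible by Proposition \ref{irr}. Its potential is hyperk\"ahler over $\fc_\rs$, by Proposition \ref{KNprop}(ii) and the description of stabilizers in \S\ref{genus}. Thus $\eta_G(\Sigma)$ is a hyperk\"ahler variety.

For two circles on the same component, Part (ii) is reduction in stages. For circles on different components, we change the order of the reductions so as to glue the two genus-zero varieties first. Theorem \ref{genus0} identifies the result, and closing the handles gives Part (ii). Part (iii) is contained in Theorem \ref{genus0}, and Part (iv) holds by definition.
\end{proof}

\begin{ex}
For $G=\mathrm{SL}_2$ the variety $\Z_3$ is $\C^2\otimes\C^2\otimes\C^2$, and for $G=\mathrm{SL}_3$ it is the closure of the minimal nilpotent orbit of $E_6$ \cite{BFN2}. By the uniqueness in Theorem \ref{exist}, $\rho_3$ defines the flat metric in the first case and the standard $E_6$-invariant cone metric in the second. Theorem \ref{B}(iii) exhibits their potentials as zero-area limits, as predicted in \cite[\S5]{MT}.
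\end{ex}

\section*{Notation}
\noindent
\begin{tabular}{cl}
$\Sl$, $\J$ & principal Slodowy slice and universal centralizer\\
$\vartheta$ & Chevalley involution used for gluing\\
$\Z_n$, $\Z_{g,n}$ & Moore--Tachikawa varieties of genus zero and genus $g$\\
$A_n$, $\xi_0$ & coordinate ring of $\Z_n$ and its grading derivation\\
$\mu^{(k)}$, $\mu_u^{(k)}$ & holomorphic and real moment maps of the $k$th leg\\
$\rho\circ\rho'$ & potential obtained by gluing along one leg\\
$\kappa_a$, $\nu_a$ & potentials of the cylinder and the disc of area $a$\\
$\rho_n$, $\rho_{n,a}$ & potentials on $\Z_n$ at area zero and area $a$\\
$\ord\tau$, $\ini\tau$ & order and initial form of a tensor along a degeneration
\end{tabular}

\begin{thebibliography}{99}
\bibitem{Ara} T.~Arakawa, Chiral algebras of class $\mathcal S$ and Moore--Tachikawa symplectic varieties, arXiv:1811.01577.
\bibitem{Bel} G.~Bellamy, Coulomb branches have symplectic singularities, \emph{Lett. Math. Phys.} 113 (2023).
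\bibitem{BBEGZ} R.~Berman, S.~Boucksom, P.~Eyssidieux, V.~Guedj, and A.~Zeriahi, K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties, \emph{J. Reine Angew. Math.} 751 (2019).
\bibitem{Bi1} R.~Bielawski, Hyperk\"ahler structures and group actions, \emph{J. London Math. Soc.} 55 (1997).
\bibitem{Bi2} R.~Bielawski, On the Moore--Tachikawa varieties, \emph{J. Geom. Phys.} 183 (2023).
\bibitem{BLXZ} H.~Blum, Y.~Liu, C.~Xu, and Z.~Zhuang, The existence of the K\"ahler--Ricci soliton degeneration, \emph{Forum Math. Pi} 11 (2023).
\bibitem{BFN1} A.~Braverman, M.~Finkelberg, and H.~Nakajima, Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II, \emph{Adv. Theor. Math. Phys.} 22 (2018).
\bibitem{BFN2} A.~Braverman, M.~Finkelberg, and H.~Nakajima, Ring objects in the equivariant derived Satake category from Coulomb branches, \emph{Adv. Theor. Math. Phys.} 23 (2019), arXiv:1706.02112.
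\bibitem{Bro} B.~Broer, Line bundles on the cotangent bundle of the flag variety, \emph{Invent. Math.} 113 (1993).
\bibitem{CC} Y.~Chen, S.-K.~Chiu, M.~Hallgren, G.~Sz\'ekelyhidi, T.~D.~T\^o, and V.~Tosatti, On K\"ahler--Einstein currents, preprint (2025).
\bibitem{CM1} P.~Crooks and M.~Mayrand, Symplectic reduction along a submanifold, arXiv:2107.03198.
\bibitem{CM2} P.~Crooks and M.~Mayrand, The Moore--Tachikawa conjecture via shifted symplectic geometry, arXiv:2409.03532.
\bibitem{DS} A.~Dancer and A.~Swann, Hyperk\"ahler metrics associated to compact Lie groups, \emph{Math. Proc. Cambridge Philos. Soc.} 120 (1996).
\bibitem{Dem} J.-P.~Demailly, \emph{Complex analytic and differential geometry}, online book.
\bibitem{Don} S.~K.~Donaldson, Nahm's equations and the classification of monopoles, \emph{Comm. Math. Phys.} 96 (1984).
\bibitem{GMT} D.~Gaiotto, G.~W.~Moore, and Y.~Tachikawa, On 6d $\mathcal N=(2,0)$ theory compactified on a Riemann surface with finite area, \emph{Prog. Theor. Exp. Phys.} (2013).
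\bibitem{GK} V.~Ginzburg and D.~Kazhdan, Algebraic symplectic manifolds arising in Sicilian theories, unpublished.
\bibitem{GGK} D.~Greb, H.~Guenancia, and S.~Kebekus, Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups, \emph{Geom. Topol.} 23 (2019).
\bibitem{GGZ} V.~Guedj, H.~Guenancia, and A.~Zeriahi, Continuity of singular K\"ahler--Einstein potentials, \emph{Int. Math. Res. Not.} (2023).
\bibitem{HL} J.~Han and C.~Li, On the Yau--Tian--Donaldson conjecture for generalized K\"ahler--Ricci soliton equations, \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem{HKLR} N.~Hitchin, A.~Karlhede, U.~Lindstr\"om, and M.~Ro\v cek, Hyperk\"ahler metrics and supersymmetry, \emph{Comm. Math. Phys.} 108 (1987).
\bibitem{Kro} P.~B.~Kronheimer, A hyperk\"ahler structure on the cotangent bundle of a complex Lie group, arXiv:math/0409253.
\bibitem{Li} C.~Li, Notes on weighted K\"ahler--Ricci solitons and application to Ricci-flat K\"ahler cone metrics, preprint (2021).
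\bibitem{LWX} C.~Li, X.~Wang, and C.~Xu, Algebraicity of the metric tangent cones and equivariant K-stability, \emph{J. Amer. Math. Soc.} 34 (2021).
\bibitem{Loe} J.-J.~Loeb, Action d'une forme r\'eelle d'un groupe de Lie complexe sur les fonctions plurisousharmoniques, \emph{Ann. Inst. Fourier} 35 (1985).
\bibitem{Mai} M.~M.~Maiza, Nahm--Kirchhoff moduli spaces, hyperk\"ahler quotient and 2D field theories, arXiv:2610.03384.
\bibitem{MT} G.~W.~Moore and Y.~Tachikawa, On 2d TQFTs whose values are holomorphic symplectic varieties, \emph{String-Math 2011}, arXiv:1106.5698.
\bibitem{NO} Y.~Namikawa and Y.~Odaka, Canonical torus action on symplectic singularities, preprint (2025).
\bibitem{Nee} A.~Neeman, The topology of quotient varieties, \emph{Ann. of Math.} 122 (1985).
\bibitem{Ngh} T.-T.~Nghiem, On the regularity of conical Calabi--Yau potentials, \emph{Ann. Polon. Math.} (2023).
\bibitem{XZ} C.~Xu and Z.~Zhuang, Stable degenerations of singularities, \emph{J. Amer. Math. Soc.} 38 (2025).
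\bibitem{Zhu} Z.~Zhuang, Equivariant K-stability and optimal destabilization, \emph{Invent. Math.} 226 (2021).
\end{thebibliography}

\end{document}
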